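\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\at}{{\rm at}}
\newcommand{\tet}{{\rm tet}}
\newcommand{\oct}{{\rm oct}}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\vor}{vor}
\DeclareMathOperator{\dist}{dist}

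\title{\bf Crystallization of point nuclei\\ in the Thomas--Fermi--Dirac model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that point nuclei in $\R^3$ crystallize in the Thomas--Fermi--Dirac model. For every nuclear charge there is an interval of densities in which the face-centred cubic lattice is the only ground state among all periodic configurations, with arbitrary periods and arbitrarily many nuclei per cell. The interval begins at the density where the neutral atoms are forced to overlap, and this threshold is sharp. The nuclei interact by Coulomb forces only, and the constants of the model are arbitrary.

The excess energy controls the number of defects, the area of stacking faults and the elastic distortion, uniformly in the size of the cell.

In the proof, the electrostatic potential of the perfect crystal is cut into tetrahedral and octahedral pieces, which are reassembled into a trial potential for an arbitrary configuration. Defects are handled by a localized form of the Hales--Ferguson inequality for sphere packings.
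\end{abstract}

\section{Introduction}

We study identical point nuclei of charge $Z>0$. They occupy a discrete set $X\subset\R^3$ which is invariant under a lattice
\begin{equation}
\Ga=\Z{\bf a}_1+\Z{\bf a}_2+\Z{\bf a}_3 ,
\end{equation}
and $N\ge1$ denotes the number of nuclei in the cell $T:=\R^3/\Ga$. The electrons are described by their density $\rho\ge0$. In the Thomas--Fermi--Dirac (TFD) model \cite{Dirac,Lieb}, this density and the electrostatic potential $\phi$ satisfy
\begin{align}
-\Delta\phi&=Z\sum_{x\in X}\de_x-\rho, \label{Poisson}\\
\tfrac53c_1\rho^{2/3}-\tfrac43c_2\rho^{1/3}&=\phi+{\rm const}\qquad\mbox{where }\rho>0 .
\end{align}
Here $c_1\rho^{5/3}$ is the kinetic energy density of the Fermi gas and $-c_2\rho^{4/3}$ is its exchange energy density. The constants $c_1,c_2>0$ are arbitrary, so their physical values are allowed. Equation \eqref{Poisson} requires a neutral cell:
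\begin{equation}\label{neutral}
\int_T\rho\,dy=NZ .
\end{equation}
This is a classical model of compressed matter, see \cite{SK,FMT}.

Periodic ground states with prescribed periods were constructed for models of Thomas--Fermi type in \cite{LS,CLL}. Komech \cite{K} constructed them in the Schr\"odinger--Poisson model, minimizing also over the positions of the ions in the cell. Such constructions work for every lattice, so they do not tell which lattice is chosen by the energy; even local minimality with respect to $\Ga$ is posed as an open question in \cite{K}. Behind it stands the \emph{crystal problem} \cite{LBL,BL}: does a large number of nuclei and electrons minimize its energy by forming a lattice?

We solve this problem for the TFD model in an interval of densities. The neutral TFD atom is a ball of finite radius $R$. Let
\[
n_c:=\frac1{4\sqrt2\,R^3}
\]
be the number density of a close packing of such balls. For densities $n\le n_c$ every packing is a ground state, so no lattice is selected. We prove that for $n_c<n<n_c+\Delta n$, with some $\Delta n>0$, the face-centred cubic (fcc) lattice has strictly less energy per nucleus than every other configuration of density $n$, whatever $\Ga$ and $N$ are. This holds for every $Z$. The precise statement is Theorem \ref{main}.

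\smallskip
The proof rests on the following four points.

\smallskip
I. The interaction is not a sum of pair potentials, and the superposition of atoms does not give even its order of magnitude. If the atoms overlap to a depth $\de$, then the superposed potentials yield an energy of order $\de^4$, while the true order is $\de^{7/2}$. Moreover, the electron density has a free boundary. We never differentiate the true energy. Instead we write it as a maximum over potentials, so that every trial potential gives a lower bound.

\smallskip
II. The trial potential must be exact for the perfect crystal, and it must be defined without a global reference lattice, since dislocations may be present. We cut the potential of the fcc crystal along the faces of the tetrahedra and octahedra formed by the nuclei. All faces carry the same symmetric function. Hence the pieces can be deformed and glued along any local arrangement of tetrahedra and octahedra.

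\smallskip
III. The same gluing selects fcc among the close-packed stackings, with no lattice sums. For any stacking it produces a trial potential with exactly the fcc energy. If two tetrahedra share a face, this potential has a kink there, so it is not the maximizer. Thus every stacking fault raises the energy.

\smallskip
IV. Since the atoms overlap, the Kepler bound applies only after they are shrunk. This costs an error proportional to $N$, which is too large. We localize the Hales--Ferguson inequality so that the error is proportional to the number of defects.

\smallskip
We do not obtain an explicit value of $\Delta n$. Some upper restriction is expected, since the body-centred cubic lattice is conjectured to win at very high density. The only computer-assisted ingredient is the published theorem of Hales and Ferguson \cite{H05,FH}. Our exact result does not cover models with a gradient term, such as that of \cite{K}; see Remark \ref{rem} iii).

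\medskip
We turn to earlier work. For electronic models of Thomas--Fermi type, Blanc and Le Bris \cite{BLB} proved periodicity of the optimal nuclear positions in one dimension. In the Schr\"odinger--Poisson model, Komech and Kopylova established dynamical stability of crystals whose smeared ions add up to a constant density, see \cite{KK}.

For classical particles, Theil \cite{Theil} proved crystallization in the plane for a class of pair potentials. Flatley and Theil \cite{FT} obtained the fcc lattice in $\R^3$ for a class of two- and three-body potentials. Our main inequality has the same form as theirs, with a count of defects plus a sum of squared bond distortions. S\"ut\H o \cite{Suto} found periodic ground states for band-limited pair potentials.

For point charges in a uniform background, optimality of a lattice is known in dimensions 8 and 24 \cite{CKMRV,PS}. Proofs in the plane were announced recently in \cite{OAI,MS}. In $\R^3$, the recent results \cite{MN,LW} compare Bravais lattices with each other. Local lower bounds for Coulomb energies go back to Onsager and to Lieb and Narnhofer \cite{LN}. Muratov and Simon \cite{MS} make such a bound sharp at the planar crystal by duality with a comparison potential, which is close in spirit to points I and II. To our knowledge, crystallization of point nuclei in $\R^3$ has not been proved before in any model of electronic structure.

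\medskip
Section 2 contains the definitions and the main results. Section 3 introduces the dual functional, and Section 4 treats the fcc crystal. In Section 5 we deform a single tetrahedron or octahedron. In Section 6 we assemble the trial potential and prove the main results. The packing inequality is derived in the Appendix.

\section{The ground state}

\subsection{Energy per cell}

We measure the density in units of $(c_2/2c_1)^3$ and add to the energy a multiple of the fixed charge \eqref{neutral}. Then the local energy density becomes
\[
j(\rho)=a\rho\,(\rho^{1/3}-1)^2,\qquad a>0 .
\]
The unit of length is still free; changing it only changes $a$ and $Z$. We call $\rho$ \emph{admissible} if $0\le\rho\in L^{5/3}(T)$ and \eqref{neutral} holds. The energy per cell is
\begin{equation}\label{energy}
\E(\rho,X):=\int_Tj(\rho)\,dy+\lim_{r\to0}\Big[\frac12\int_{T_r}|\na\phi|^2dy-\frac{NZ^2}{8\pi r}\Big],
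\qquad E(X):=\inf_\rho\E(\rho,X).
\end{equation}
Here $\phi$ solves \eqref{Poisson}, $T_r:=\{y\in T:\dist(y,X)>r\}$, and the subtracted term is the self-energy of the nuclei. The infimum is taken over admissible densities. Note that $E(X)/N$ does not increase if $\Ga$ is replaced by a sublattice.

Cardinalities of periodic sets, and numerical sums over them, are always taken per cell. Sums of functions run over the whole set.

\subsection{The neutral atom}

The Legendre transform of $j$ is
\begin{equation}\label{F}
F(t):=\sup_{\rho\ge0}\,[t\rho-j(\rho)]=\int_0^{\max(t,0)}f(t')\,dt',\qquad
f(t):=\Big(\frac{4+\sqrt{1+15t/a}}5\Big)^3 .
\end{equation}
The supremum is attained at $\rho=f(t)$ for $t>0$, and at $\rho=0$ for $t\le0$. The function $f$ is analytic and increasing on $[0,\infty)$, and
\begin{equation}\label{fder}
f(0)=1,\qquad |f^{(k)}(t)|\le C_k(1+t)^{3/2-k}.
\end{equation}

We use the known description of the neutral atom, due to Benguria and Lieb \cite[Section VI]{Lieb}. Its potential $u$ is radial, positive in an open ball $B$ and zero outside, and
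\begin{equation}\label{atom}
-\Delta u=Z\de_0-\rho_\at,\qquad \rho_\at=f(u)1_B,\qquad \int\rho_\at\,dy=Z .
\end{equation}
We choose the unit of length so that $B$ has radius $1$. By \eqref{atom}, $u-Z/(4\pi r)$ is bounded, $u$ is of class $C^{1,1}$ away from the origin, and
\begin{equation}\label{uprop}
u(1)=u'(1)=0,\qquad u''(1-0)=1,\qquad r|u'|+r^2|u''|\le C(1+u).
\end{equation}
Let $E_\at$ be the energy of the atom, defined as in \eqref{energy} with $\R^3$ in place of $T$. We write $u_x,\rho_x,B_x$ for the translates of $u,\rho_\at,B$ centred at $x$.

From now on, the positive constants $c,C$ and the constants implied by $\asymp$ and $O(\cdot)$ depend only on $a$ and $Z$. Constants $C_\de$ may also depend on $\de$.

\subsection{Main results}

Let $L_d$ be the fcc lattice with minimal distance $d$. Its volume per point is $v_d=d^3/\sqrt2$. We always write
\[
d=2-\de ,
\]
so that $\de$ is the depth to which neighbouring atoms overlap. Let $z_1,\dots,z_{12}$ be the shortest vectors of $L_d$.

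\begin{defin}
Suppose that exactly twelve other nuclei $x_1,\dots,x_{12}$ lie within distance $5/2$ of $x\in X$. Then
\[
D(x):=\min\Big\{1,\ \min\sum_{i=1}^{12}|x_i-x-Oz_i|^2\Big\},
\]
where the inner minimum is over $O\in O(3)$ and over the numberings of the $x_i$. Otherwise $D(x):=1$.
\end{defin}

Our main result is the following.

\begin{theorem}\label{main}
For any $Z,c_1,c_2>0$ there is $\de_0>0$ such that the following statements hold for $0<\de<\de_0$.
\medskip\\
i) For $X=L_d$ and any $\Ga\subset L_d$, the functional $\E(\cdot,X)$ has a unique minimizer $\rho^0$. It is $L_d$-periodic, and
\[
E(L_d)=N\big(E_\at+W(\de)\big),\qquad W(\de)\asymp\de^{7/2}.
\]
ii) There are numbers $p=p(\de)\asymp\de^{5/2}$ and $\gamma=\gamma(\de)>0$ such that, for all $\Ga$, $N$ and $X$,
\begin{equation}\label{mainineq}
E(X)-N\big(E_\at+W(\de)\big)+p\,\big(|T|-Nv_d\big)\ \ge\ \gamma\sum_{x\in X}D(x).
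\end{equation}
iii) If $|T|\le Nv_d$, then $E(X)\ge N(E_\at+W(\de))$. Equality holds only if $X$ is congruent to $L_d$.
\end{theorem}

The number $p$ is the pressure of the crystal. The theorem also gives crystallization in the thermodynamic limit, in boxes which need not fit the lattice.

\begin{cor}\label{cube}
Fix $0<\de<\de_0$, and let $T$ be the cubic torus of volume $Nv_d$. Then, for all large $N$,
\[
0\le\inf_XE(X)-N\big(E_\at+W(\de)\big)\le C_\de N^{2/3}.
\]
Every $X$ whose energy is within $N^{2/3}$ of the infimum satisfies $\sum_xD(x)\le C_\de N^{2/3}$.
\end{cor}

\begin{remarks}\label{rem}
i) The threshold $\de=0$ is sharp. Indeed, $E(X)\ge NE_\at$, with equality exactly when the balls $B_x$ are disjoint, see Section \ref{sclose}.
\smallskip\\
ii) Let $|T|=Nv_d$, and let the nuclei move so that the sum of their kinetic energy and $E(X)$ is conserved. Then $\gamma\sum D(x)$ is bounded for all times by the initial excess of energy. This stability is uniform in $N$.
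\smallskip\\
iii) Inequality \eqref{mainineq} remains true if a term $\varkappa\int|\na\sqrt\rho|^2$ with $\varkappa>0$ is added to $\E$. The energy per nucleus of $L_d$ then changes by $o(1)$ as $\varkappa\to0$, as one sees by smoothing $\rho^0$. Hence the mean of $D$ is $o(1)$, uniformly in $N$, for all configurations of the same density whose energy per nucleus does not exceed that of $L_d$. We do not prove exact periodicity for $\varkappa>0$.
\end{remarks}

\section{The dual functional}

\subsection{The duality identity}

Let $U:=\sum_xu_x$ and $\bar\rho:=\sum_x\rho_x$. For $w\in H^1(T)\cap C(T)$ we set
\begin{equation}\label{J}
J_X(w):=\int_T\Big[\frac12\sum_{x\ne x'}\na u_x\cdot\na u_{x'}-\sum_xj(\rho_x)+\bar\rho\,(U+w)-F(U+w)-\frac12|\na w|^2\Big]dy .
\end{equation}
The potential of an admissible density is $\phi=U+w_\rho$, where $-\Delta w_\rho=\bar\rho-\rho$. Thus $w_\rho\in W^{2,5/3}\subset H^1\cap C$.

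\begin{lemma}\label{ldual}
For every admissible $\rho$ and every $w\in H^1\cap C$,
\begin{equation}\label{dual}
\E(\rho,X)-NE_\at-J_X(w)=\int_T\big[j(\rho)-(U+w)\rho+F(U+w)\big]dy+\frac12\int_T|\na(w_\rho-w)|^2dy .
\end{equation}
In particular, $E(X)\ge NE_\at+J_X(w)$.
\end{lemma}

\begin{proof}
We expand $|\na(U+w_\rho)|^2$ in \eqref{energy}. The terms $|\na u_x|^2$, with the self-energy subtracted, give $NE_\at-\int_T\sum j(\rho_x)$. Further,
\[
\int\na U\cdot\na w_\rho=\int(\bar\rho-\rho)U,\qquad
\frac12\int|\na w_\rho|^2=\frac12\int|\na(w_\rho-w)|^2+\int(\bar\rho-\rho)w-\frac12\int|\na w|^2 .
\]
This gives \eqref{dual}. Both integrands on its right are nonnegative by \eqref{F}.
\end{proof}

\subsection{Close nuclei}\label{sclose}

The next lemma is a quantitative form of Teller's no-binding theorem \cite{Teller,Lieb}.

\begin{lemma}\label{lteller}
Let all nonzero vectors of $\Ga$ be longer than $2$. Let $X'\subset X$ be $\Ga$-periodic, and let $0\le w'\in H^1\cap C$. Then there is $w\in H^1\cap C$ such that
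\[
J_X(w)\ge J_{X'}(w')+\sum_{x\in X\setminus X'}\int_{\R^3}\min\Big(u_x,\sum_{x'\in X'}u_{x'}\Big)dy .
\]
\end{lemma}

\begin{proof}
Put $\varphi:=U+w$ and $\ell(\varphi):=\frac12|\na\varphi|^2+F(\varphi)$. Green's formula and \eqref{atom} give $Zh(x)=\int(\na u_x\cdot\na h+\rho_xh)$ for $h=\varphi-u_x$, with a principal value at $x$. Also, $j(\rho_x)=\rho_xu_x-F(u_x)$. Hence \eqref{J} can be written as
\[
J_X(w)=Z\sum_x(\varphi-u_x)(x)-\lim_{r\to0}\int_{T_r}\Big[\ell(\varphi)-\sum_x\ell(u_x)\Big]dy .
\]
We start from $X'$ and $w'$, and add the remaining nuclei of the cell one at a time. When $x$ is added, we replace $\varphi$ by $\max(\varphi,u_x)$. The new potential equals $\varphi$ near the old nuclei and $u_x$ near $x$, so the first sum does not change. Since $\ell(\max)+\ell(\min)=\ell(\varphi)+\ell(u_x)$, the functional increases by
\[
\int\ell\big(\min(\varphi,u_x)\big)dy\ge\int\min(\varphi,u_x)\,dy .
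\]
Finally, $\varphi\ge\sum_{x'\in X'}u_{x'}$ at every step.
\end{proof}

Take for $X'$ one nucleus per cell and $w'=0$, passing to a sublattice of $\Ga$ if necessary. We find that $E(X)\ge NE_\at$, and that the inequality is strict if two balls overlap. If the balls are disjoint, then \eqref{dual} with $\rho=\bar\rho$ and $w=0$ gives equality. This proves Remark \ref{rem} i).

\subsection{Separated nuclei}

Let $\eta>0$ be a small constant, to be fixed in Section \ref{svol}. We call $X$ \emph{separated} if all distances in $X$ are at least $2-\eta$. Then no three balls meet. We call $B_x\cap B_{x'}$ a \emph{lens} of depth $t=2-|x-x'|$, and the complement of all balls the \emph{void}. Set
\[
m:=\bar\rho-f(U),\qquad R(U,w):=F(U+w)-F(U)-f(U)w=w^2\int_0^1(1-\lambda)f'(U+\lambda w)\,d\lambda
\]
for $w\ge0$. Since $f(0)=1$, for small $\eta$ we have
\begin{equation}\label{m}
m=-1\ \mbox{ in the void},\qquad \tfrac12\le m\le2\ \mbox{ in the lenses},\qquad m=0\ \mbox{ elsewhere}.
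\end{equation}

\begin{lemma}\label{lsep}
For separated $X$ and $w\ge0$,
\begin{equation}\label{Jsep}
J_X(w)=\sum_{\{x,x'\}}b(2-|x-x'|)+\int_T\Big[mw-R(U,w)-\frac12|\na w|^2\Big]dy .
\end{equation}
The function $b$ is convex and $C^1$ on $(-\infty,\eta]$, and vanishes for $t\le0$. For $0<t\le\eta$ it satisfies $b(t)\asymp t^4$ and $b'(t)\asymp t^3$.
\end{lemma}

\begin{proof}
The integral in \eqref{Jsep} equals $J_X(w)-J_X(0)$. The integrand of $J_X(0)$ vanishes outside the lenses. We have $\int\na u_x\cdot\na u_{x'}=-\int\rho_{x'}u_x$, because $u_x(x')=0$. Therefore one lens contributes
\[
b(t)=\int_{B_x}\big[F(u_{x'})-R(u_x,u_{x'})\big]dy .
\]
Let $\pa$ denote the derivative in the direction $x'-x$. Differentiating twice in the position of $x'$, we get
\[
b''(t)=\int_{B_x\cap B_{x'}}\Big\{\big[f(u_{x'})+f(u_x)-f(u_x+u_{x'})\big]\pa^2u_{x'}+O(|\pa u_{x'}|^2)\Big\}dy .
\]
By \eqref{uprop} the integrand tends to $1$ uniformly as $t\to0$. The volume of the lens is $\asymp t^2$, so $b''(t)\asymp t^2$.
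\end{proof}

A lens of depth $t$ lies in a cylinder of height $t$ and radius $\sqrt t$. The trace of an $H^1$ function on a plane belongs to $L^4$. Applying H\"older's inequality in each cross-section, we obtain
\begin{equation}\label{lens}
\int_{\rm lens}|h|\,dy\le Ct^{7/4}\|h\|_{H^1}.
\end{equation}

\section{The fcc lattice}

In this section $X=\Ga=L_d$, and $\de$ is small.

\subsection{The electrostatic potential}

\begin{pro}\label{pfcc}
Theorem \ref{main} i) holds. The potential of $\rho^0$ can be chosen as $\phi^0=U+w^0$, where $0\le w^0\le1$ and
\begin{equation}\label{EL}
-\Delta w^0=\bar\rho-\rho^0,\qquad \rho^0=f(\phi^0)1_{\{\phi^0>0\}} .
\end{equation}
The function $w^0$ is invariant under all symmetries of $L_d$, and $J_X(w^0)=\max J_X=W(\de)$. Moreover,
\begin{equation}\label{west}
\|w^0\|_{H^1}+\|w^0\|_{W^{2,1}}\le C\de^{7/4},\qquad \int_T|m|\,w^0dy\le C\de^{7/2}.
\end{equation}
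\end{pro}

\begin{proof}
{\it Existence.} We replace $j$ by its convex envelope $j_*=j\,1_{[1,\infty)}$. Up to a constant, the energy becomes $\int[j_*(\rho)-U\rho+\frac12|\na w_\rho|^2]$. This functional is strictly convex, continuous and coercive on the admissible subset of $L^{5/3}$, since $U\in L^{5/2}$. Let $\rho^0$ be its minimizer. For a suitable additive constant in $w^0=w_{\rho^0}$, we have $j_*'(\rho^0)\ge\phi^0$, with equality where $\rho^0>0$. Thus $\rho^0=f(\phi^0)$ where $\phi^0>0$, $\rho^0\le1$ where $\phi^0=0$, and $\rho^0=0$ where $\phi^0<0$.

On the set $\{w^0<0\}$ this gives $\rho^0\le f(U)1_{\{U>0\}}\le\bar\rho$, by \eqref{m}. So $-\Delta w^0\ge0$ on this set. Multiplying by the negative part of $w^0$ and integrating, we see that the negative part is constant. If it were nonzero, then $w^0$ would be a negative constant and $\rho^0=\bar\rho$. This is impossible, because $f(U)<\bar\rho$ in the lenses. Hence $w^0\ge0$.

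On the set $\{\phi^0=0\}$ we now have $U=w^0=0$. Therefore $\Delta w^0=0$ and $\rho^0=\bar\rho=0$ almost everywhere on it. This proves \eqref{EL}. Consequently, the right side of \eqref{dual} vanishes for the pair $(\rho^0,w^0)$, for any $\Ga\subset L_d$. So $\rho^0$ minimizes the original energy and $w^0$ maximizes $J_X$. By \eqref{dual}, any minimizer $\rho$ has $\na w_\rho=\na w^0$, so it equals $\rho^0$. Uniqueness implies the symmetry of $\rho^0$, and hence of $w^0$.

\smallskip
{\it Upper bounds.} We multiply \eqref{EL} by $w^0$. Since $\rho^0\ge f(U)$ where $w^0>0$, we get $\int|\na w^0|^2\le\int mw^0$. By \eqref{m} and \eqref{lens},
\[
\|\na w^0\|_{L^2}^2+\int_{\rm void}w^0\le C\de^{7/4}\|w^0\|_{H^1}\le C\de^{7/4}\Big(\|\na w^0\|_{L^2}+\int_{\rm void}w^0\Big).
\]
The last step is the Poincar\'e inequality, as the volume of the void is bounded below. This proves the $H^1$ bound and the second bound in \eqref{west}. Then \eqref{Jsep} gives $W(\de)\le6b(\de)+\int mw^0\le C\de^{7/2}$.

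Next, $\Delta w^0=h_1+h_2$, where
\[
h_1:=f(U+w^0)-f(U),\qquad h_2:=-m-1_{\{\phi^0=0\}} .
\]
By \eqref{fder}, $0\le h_1\le C(1+U+w^0)^{1/2}w^0$. Hence $\|h_1\|_{L^2}\le C\|w^0\|_{L^6}\le C\de^{7/4}$. Further, $|h_2|\le2$, and $h_2\ge0$ outside the lenses. Since $\int h_2=-\int h_1\le0$, it follows that $\|h_2\|_{L^1}\le C\de^2$. Therefore
\[
\|\Delta w^0\|_{L^{8/7}}\le C\de^{7/4},\qquad \|\Delta w^0\|_{L^2}\le C\de .
\]
The first bound gives the $W^{2,1}$ estimate by the Calder\'on--Zygmund inequality. The second gives $w^0\le C\de\le1$.

\smallskip
{\it Lower bound.} Let $z$ be the centre of a lens, and let $w(y):=\lambda\de\max(\frac12\sqrt\de-|y-z|,0)$. The support of $w$ does not meet the void. By \eqref{Jsep}, $J_X(w)\ge(c\lambda-C\lambda^2)\de^{7/2}$. A small fixed $\lambda$ gives $W(\de)\ge c\de^{7/2}$.
\end{proof}

\subsection{Absence of mirror symmetry}

The nearest-neighbour bonds of $L_d$ are the edges of a tiling of $\R^3$ by regular tetrahedra and octahedra, which we call \emph{tiles}. There are two tetrahedra, one octahedron and six edges per lattice point. Tiles of the same kind are equivalent under the symmetries of $L_d$, and every symmetry of a tile is a symmetry of $L_d$. Each face belongs to a tetrahedron. Hence
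\begin{equation}\label{trace}
\mbox{\it on all faces, $w^0$ is one and the same symmetric function of the barycentric coordinates.}
\end{equation}
The planes of the faces are not mirror planes of the lattice. The next lemma shows that the potential detects this.

\begin{lemma}\label{lmirror}
Let $\Sigma$ be a face with vertex $0$ and normal $n$. Then $\pa_nw^0(y)\ne0$ at some interior point $y$ of $\Sigma$ with $|y|<1/2$.
\end{lemma}

\begin{proof}
In $B_0\setminus\{0\}$ we have $\Delta\phi^0=f(\phi^0)$, so $\phi^0$ is real analytic there. Suppose that the lemma fails. Since $U$ is radial for $|y|<1/2$, the function $\phi^0$ and its mirror image in the plane of $\Sigma$ have the same Cauchy data on an open part of this plane. They solve the same equation and are analytic, so they coincide in $B_0\setminus\{0\}$.

By symmetry, the same holds for all three faces at $0$ of the tetrahedron containing $\Sigma$. The product of two such reflections is a rotation about an edge by $2\arccos(1/3)$, which is an irrational multiple of $\pi$. So $\phi^0$ is invariant in $B_0$ under all rotations about three different axes, and thus it is radial. By periodicity it is radial in every $B_x$. In a lens $B_0\cap B_x$, the vector $\na\phi^0(y)$ is then parallel to both $y$ and $y-x$, so it vanishes. This contradicts $\Delta\phi^0\ge1$.
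\end{proof}

\section{Variation of the energy of a tile}

\subsection{Deformed tiles}

Let $P$ be a tile of $L_d$. The regular tetrahedron and octahedron are infinitesimally rigid, and their numbers of edges are $3\cdot4-6$ and $3\cdot6-6$. Hence the edge lengths are smooth local coordinates on the space of shapes. For $s=(s_e)$ with $|s|\le c$, let $P_s$ be the nearby polyhedron whose edge $e$ has length $d+s_e$.

Let $\Phi_s:P\to P_s$ be the following map, which sends vertices to vertices. For a tetrahedron it is affine. For an octahedron it sends the centre to the mean of the vertices, and it is affine on each of the eight simplices spanned by the centre and a face. For a function $h\ge0$ on $P$ we put $h_s:=h\circ\Phi_s^{-1}$ and
\[
\M(s,h):=\int_{P_s}mh_s\,dy,\qquad \Q(s,h):=\int_{P_s}\Big[R(U,h_s)+\frac12|\na h_s|^2\Big]dy,\qquad \Psi_P:=\M-\Q .
\]
Here $U$ and $m$ are generated by the vertices of $P_s$. No other ball of the lattice meets $P$, so \eqref{Jsep} gives
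\begin{equation}\label{W}
W(\de)=6b(\de)+2\Psi^0_\tet+\Psi^0_\oct,\qquad \Psi_P^0:=\Psi_P(0,w^0).
\end{equation}

We shall change the amplitude of $w^0$ near each contact. Fix a smooth function $0\le\zeta\le1$ which equals $1$ on $[0,1/10]$ and vanishes on $[1/5,\infty)$. Let $\zeta_e(y):=\zeta(|y-z_e|)$, where $z_e$ is the midpoint of the edge $e$. These functions have disjoint supports, and $\zeta_e$ vanishes on the faces not containing $e$. Set $\zeta_0:=1-\sum_e\zeta_e$ and
\begin{equation}\label{hal}
h^\al:=\Big(\zeta_0+\sum_e(1+\al_e)\zeta_e\Big)w^0,\qquad |\al_e|\le1 .
\end{equation}
For small $\de$ and $|s|$, the lens of the edge $e$ in $P_s$ lies in the image of the set $\{\zeta_e=1\}$.

\subsection{The expansion}

\begin{pro}\label{ptile}
There are numbers $g_P,q_P$, depending only on $\de$ and on the kind of the tile, such that
\begin{equation}\label{tile}
\Psi_P(s,h^\al)\ge\Psi_P^0+\sum_e\Big[-g_P(1+\al_e)s_e+q_P\al_e-C\de^{7/2}\al_e^2-C\de^{7/4}s_e^2\Big].
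\end{equation}
They satisfy
\begin{equation}\label{gq}
|\Psi_P^0|+|q_P|\le C\de^{7/2},\qquad q_\tet+q_\oct=0,\qquad g:=2g_\tet+2g_\oct\asymp\de^{5/2}.
\end{equation}
\end{pro}

\begin{proof}
We pull all integrals back to $P$. On each simplex, the linear part $A_s$ of $\Phi_s$ is smooth in $s$. Bounds for second derivatives are understood as Lipschitz bounds for first derivatives.

\smallskip
{\it i) The term $\Q$.} By \eqref{uprop}, the function $U\circ\Phi_s$ and its $s$-derivatives of order at most two are bounded by $C(1+U\circ\Phi_s)$. We use the integral formula for $R$, the bounds \eqref{fder}, and $w^0\le1$. They show that the integrand of $\Q(s,h^\al)$ and its derivatives of order at most two in $(s,\al)$ are bounded by
\[
C(1+U\circ\Phi_s)^{1/2}(w^0)^2+C|\na w^0|^2 .
\]
By \eqref{west}, $\Q(s,h^\al)$ and these derivatives are therefore $O(\de^{7/2})$.

\smallskip
{\it ii) Second derivatives of $\M$.} We write
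\[
m=\sum_x1_{B_x}-1+\Big[\sum_x\big(f(u_x)-1\big)-\big(f(U)-1\big)\Big].
\]
The bracket vanishes near the vertices. Hence its pull-back is uniformly $C^{1,1}$ in $s$. The ball $B_x$ meets only the simplices with vertex $x$. In polar coordinates about $x$, such a simplex contributes
\[
\det A_s\int d\omega\int_0^{1/|A_s\omega|}h(x+r\omega)\,r^2dr ,
\]
where $\omega$ runs over a fixed spherical triangle. Two derivatives in $s$ produce at most one radial derivative of $h$, at a radius in $I=[0.9,1.1]$. Moreover,
\[
\sup_{r\in I}\big(|h|+|\pa_rh|\big)\le C\int_I\big(|h|+|\pa_rh|+|\pa_r^2h|\big)dr .
\]
Thus $|\pa_s^2\M(s,h)|\le C\|h\|_{W^{2,1}}$. Put $\M_0(s):=\M(s,\zeta_0w^0)$ and $\M_e(s):=\M(s,\zeta_ew^0)$. By \eqref{west},
\begin{equation}\label{Mest}
|\M_0(0)|+|\M_e(0)|\le C\de^{7/2},\qquad |\pa_s^2\M_0|+|\pa_s^2\M_e|\le C\de^{7/4}.
\end{equation}

\smallskip
{\it iii) First derivatives of $\M$.} By \eqref{m}, $\M_0(s)\le0$ for all $s$. If $s_e=0$, then the lens of $e$ has depth $\de$, so $\M_e(s)\le C\de^{7/2}$ by \eqref{lens} and \eqref{west}. We insert these upper bounds into Taylor's formula at the points with $s_{e'}=\pm\de^{7/8}$ and all other coordinates zero. With \eqref{Mest} this gives
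\[
|\pa_{s_{e'}}\M_0(0)|\le C\de^{21/8}\ \mbox{ for all }e',\qquad |\pa_{s_{e'}}\M_e(0)|\le C\de^{21/8}\ \mbox{ for }e'\ne e .
\]

\smallskip
{\it iv) Proof of \eqref{tile}.} We have $\Psi_P(s,h^\al)=\M_0+\sum_e(1+\al_e)\M_e-\Q$. The symmetries of $P$ preserve $w^0$ and act transitively on the edges. So the derivatives
\[
-g_P:=\pa_{s_e}\Psi_P,\qquad q_P:=\pa_{\al_e}\Psi_P\qquad\mbox{at }s=0,\ \al=0
\]
do not depend on $e$. The first bound in \eqref{gq} follows from i) and \eqref{Mest}. By i) and iii), $\pa_{s_e}\M_e(0)=-g_P+O(\de^{21/8})$. Hence
\[
\al_e\big(\M_e(s)-\M_e(0)\big)=-g_P\al_es_e+O\big(\de^{21/8}|\al||s|+\de^{7/4}|s|^2\big).
\]
The other second-order terms of the Taylor expansion are $O(\de^{7/4}|s|^2+\de^{7/2}|\al|^2)$. Since $2\de^{21/8}|\al||s|\le\de^{7/2}|\al|^2+\de^{7/4}|s|^2$, we obtain \eqref{tile}.

\smallskip
{\it v) The coefficients.} Take $s=0$ and the same value of $\al_e$ for all edges of the lattice. This defines a periodic trial function, and $J_X$ is maximal at $\al=0$. Hence $12q_\tet+12q_\oct=0$.

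Now take $\al=0$ and $s_e=\pm\de$ for all edges. The transported function is a dilation of $w^0$, so it is a trial function for $L_{d\pm\de}$. By \eqref{W} and \eqref{tile},
\[
W(\de\mp\de)\ge W(\de)-6b(\de)\mp6g\de-C\de^{15/4}.
\]
Here $W(0)=0$, $W(\de)\asymp W(2\de)\asymp\de^{7/2}$ and $b(\de)\le C\de^4$. The two signs give $g\ge c\de^{5/2}$ and $g\le C\de^{5/2}$.
\end{proof}

\subsection{Two modifications}

The first modification will be used next to defects, and the second one at stacking faults.

\begin{lemma}\label{lmod}
i) Let $0\le\theta\le1$ and $|\na\theta|\le C$. If $\zeta_0$ is replaced by $\theta\zeta_0$ in \eqref{hal}, then $\Psi_P$ decreases by at most $C\de^{7/2}$.
\medskip\\
ii) Let $P$ be a tetrahedron. For each face $\Sigma$ there is a smooth function $\xi_\Sigma$ on $P$ which vanishes on the other faces. Its trace on $\Sigma$ is a symmetric function of the barycentric coordinates, the same for all $\Sigma$. For any set $\cS$ of faces and $0<t\le t_0(\de)$, the function $h:=h^\al+t\sum_{\Sigma\in\cS}\xi_\Sigma$ is nonnegative, and
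\begin{equation}\label{twin}
\Psi_P(s,h)\ge\Psi_P(s,h^\al)+\frac t2\,\#\cS-C_\de t|s|^2 .
\end{equation}
\end{lemma}

\begin{proof}
i) The term $\M$ does not decrease, because $m\le0$ on the image of the support of $\zeta_0$. The term $\Q$ remains between $0$ and $C\de^{7/2}$.

ii) Let $n$ be the outer normal to $\Sigma$. At the point given by Lemma \ref{lmirror} we have $w^0>0$, since $w^0\ge0$ and $\na w^0\ne0$ there. Choose $\xi_\Sigma$ with small support near this point, such that $\int_\Sigma\xi_\Sigma\pa_nw^0=-1$. We average it over the symmetries of $P$ which preserve $\Sigma$, and transfer it to the other faces by symmetry.

On the support of $\xi_\Sigma$ we have $h^\al=w^0>0$ and $m\circ\Phi_s=0$. So for small $t$ the function $h$ is nonnegative. The difference $\Psi_P(s,h)-\Psi_P(s,h^\al)$ is independent of $\al$, smooth in $(s,t)$, and zero for $t=0$. On the same support, \eqref{EL} reads $\Delta w^0=f(U+w^0)-f(U)$. Hence the $t$-derivative of the difference at $s=0$, $t=0$ is
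\[
-\sum_{\Sigma\in\cS}\int_P\big(\xi_\Sigma\Delta w^0+\na\xi_\Sigma\cdot\na w^0\big)dy=\#\cS .
\]
Thus the difference is at least $t\,\#\cS\,(1-C_\de t-C_\de|s|)$. This implies \eqref{twin}, since $C_\de|s|\le\frac14+C_\de^2|s|^2$.
\end{proof}

\section{Arbitrary configurations}

\subsection{The volume}\label{svol}

A \emph{stacking} is the set of centres of a close packing of unit balls in hexagonal layers. We recall its geometry, see \cite[Section 1.3]{H12}. Its contact edges define a tiling by regular tetrahedra and octahedra. Each edge lies in two tiles of each kind. Each point belongs to $12$ edges, $8$ tetrahedra and $6$ octahedra, and its distance from every other tile is at least $\sqrt{8/3}$. Its twelve neighbours form the hcp pattern if two of these tetrahedra share a face, and the fcc pattern otherwise. Conversely, a packing in which every point has one of the two patterns is a stacking. It is an fcc lattice if only the fcc pattern occurs.

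\begin{defin}\label{dreg}
A point $x\in X$ is \emph{$\ve$-regular} if there is a stacking $Y$ with the following property. Some subsets of $X$ and $Y$, containing all their points within distance $10$ of $x$, are in a bijection which moves each point by less than $\ve$.
\end{defin}

For small $\ve$, the bijection carries the edges and tiles of $Y$ near $x$ to \emph{edges} and \emph{tiles} of $X$. These are determined by $X$ alone, since the edges are the pairs at distance less than $5/2$. So the tiles with a regular vertex fit together face to face. Each of them meets only the balls of its own vertices. For a regular point we set
\[
V(x):=\sum_{P\ni x}\frac{|P|}{n_P},
\]
where $n_P\in\{4,6\}$ is the number of vertices of the tile $P$. In the lattice $L_d$ we have $V(x)=v_d$. Note that $v_2=\sqrt{32}$.

\begin{pro}\label{pkepler}
For each small $\ve>0$ there are $\eta_0,c_0>0$ with the following property. Every periodic set $X$ with distances at least $2-\eta_0$ contains a periodic subset $X_0$ of $\ve$-regular points such that
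\begin{equation}\label{kepler}
|T|\ge\sum_{x\in X_0}V(x)+\big(\sqrt{32}+c_0\big)\,\#(X\setminus X_0).
\end{equation}
\end{pro}

This is proved in the Appendix. We fix a small $\ve$, then $c_0$ and $\eta\le\eta_0$, and finally we take $\de$ small. Until Section \ref{send} we assume that $X$ is separated and that $\Ga$ has no nonzero vector shorter than $100$.

Put $K_0:=\#(X\setminus X_0)$. From now on, an edge means an edge of a tile with a vertex in $X_0$. Its length is written as $d+s_e$, so that $|s_e|\le3\ve$. By symmetry and homogeneity,
\[
|P_s|=|P|+k_P\sum_es_e+O(|s|^2),\qquad k_\tet=\frac{d^2}{12\sqrt2},\quad k_\oct=\frac{d^2}{6\sqrt2}.
\]
Set $k:=2k_\tet+2k_\oct$. In the sum in \eqref{kepler}, each tile is weighted by the fraction of its vertices that lie in $X_0$. Therefore
\begin{equation}\label{vol}
|T|-Nv_d\ge c_0K_0+\sum_e\big(k_es_e-Cs_e^2\big),\qquad k_\tet/6\le k_e\le k,
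\end{equation}
and $k_e=k$ for all but $CK_0$ edges. The constant $C$ in \eqref{vol} is absolute, and we assume that $3C\ve\le k_\tet/12$. We define the pressure by
\begin{equation}\label{p}
pk:=g+b'(\de).
\end{equation}
Then $p\asymp\de^{5/2}$ by \eqref{gq} and Lemma \ref{lsep}.

\subsection{The trial potential}

Set
\[
\tau:=\de^{4/5}.
\]
An edge is \emph{strained} if $|s_e|>\tau$. A point of $X_0$ is \emph{good} if none of its tiles has a strained edge. A tile or an edge is \emph{active} if it has a good vertex. A \emph{twin face} is a common face of two tetrahedra all of whose vertices are good. Let $K_1$ be the number of strained edges, $K_2$ the number of twin faces, and $K:=K_0+K_1$. At most $CK$ points of $X$ are not good.

The four tiles around an active edge are active, and no edge of an active tile is strained. We choose the amplitudes
\[
\al_e:=-s_e/\tau\ \mbox{ for active edges},\qquad \al_e:=-1\ \mbox{ for the other edges}.
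\]
Each active tile is congruent to some $P_s$. On it we define $w$ by
\begin{equation}\label{trial}
w\circ\Phi_s:=\Big(\theta\zeta_0+\sum_e(1+\al_e)\zeta_e\Big)w^0+t\sum_{\Sigma\ {\rm twin}}\xi_\Sigma .
\end{equation}
Here $\theta$ is affine on the simplices of $P$. It equals $1$ at the good vertices, $0$ at the other vertices, and the mean of these values at the centre of an octahedron. The number $t>0$ will be chosen below. Outside the active tiles we set $w:=0$.

By \eqref{trace} and Lemma \ref{lmod} ii), the expressions \eqref{trial} agree on common faces. A face on the boundary of the union of active tiles has no good vertex. On such a face $\theta=0$, and $1+\al_e=0$ for its three edges, so $w=0$. Hence $0\le w\in H^1(T)\cap C(T)$.

\subsection{The lower bound}

\begin{pro}\label{plower}
For small $\de$ there are $t,\gamma>0$, depending only on $\de,a,Z$, such that
\[
H:=J_X(w)-NW(\de)+p\,(|T|-Nv_d)\ge\gamma\sum_xD(x).
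\]
\end{pro}

\begin{proof}
By \eqref{Jsep}, $J_X(w)$ is at least $\sum_eb(\de-s_e)$ plus the sum of $\Psi_P$ over the active tiles. We estimate each $\Psi_P$ by Proposition \ref{ptile} and Lemma \ref{lmod}.

At most $CK$ active tiles have a vertex that is not good. In each of them, the factor $\theta$ and the inactive edges cost at most $C(\de^{7/2}+\de^{7/4}\tau^2)\le C\de^{10/3}$. The numbers of active tetrahedra, octahedra and edges are $2N$, $N$ and $6N$, up to $O(K)$. So by \eqref{W},
\[
NW(\de)=\sum_{P\ {\rm active}}\Psi_P^0+\sum_{e\ {\rm active}}b(\de)+O(\de^{7/2}K).
\]
Around each active edge the terms $q_P\al_e$ cancel, by \eqref{gq}. In \eqref{vol} we replace $k_e$ by $k$ for all unstrained edges, at the cost of $C\tau K_0$. Altogether,
\begin{equation}\label{H}
H\ge(c_0-C\tau)pK_0-C\de^{10/3}K+tK_2+\sum_eH_e ,
\end{equation}
where the terms $H_e$ are of three kinds.

\smallskip
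{\it Strained edges.} Here $H_e=b(\de-s_e)+p(k_es_e-Cs_e^2)$. If $s_e>\tau$, then $H_e\ge cp\tau$ by the choice of $\ve$. If $s_e<-\tau$, then $H_e\ge(c\tau^3-C\de^{5/2})|s_e|$, and $\tau^3=\de^{12/5}\gg\de^{5/2}$. In both cases
\[
H_e\ge c\,\de^{5/2}\tau=c\,\de^{33/10}.
\]

{\it Unstrained inactive edges.} There are at most $CK$ of them. With $\lambda:=\max(-s_e,0)$,
\[
H_e=b(\de-s_e)+p(ks_e-Cs_e^2)\ge c\lambda^4-C\de^{5/2}\lambda-Cp\tau^2\ge-C\de^{10/3}.
\]

{\it Active edges.} Here
\[
H_e=b(\de-s_e)-b(\de)+p(ks_e-Cs_e^2)-g(1+\al_e)s_e-C\de^{7/2}\al_e^2-(C\de^{7/4}+C_\de t)s_e^2 .
\]
By convexity, $b(\de-s_e)-b(\de)\ge-b'(\de)s_e$. The linear terms then cancel by \eqref{p}. Since $\al_e=-s_e/\tau$ and $g/\tau\asymp\de^{17/10}$, we get
\[
H_e\ge\Big(\frac g\tau-C\de^{19/10}-C\de^{7/4}-C_\de t\Big)s_e^2\ge c\,\de^{17/10}s_e^2 ,
\]
if first $\de$ and then $t$ are small enough.

\smallskip
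Since $33/10<10/3$, the gains from $K_0$ and $K_1$ absorb the errors $C\de^{10/3}K$. Thus \eqref{H} gives
\begin{equation}\label{Hfin}
H\ge c\,\de^{33/10}K+tK_2+c\,\de^{17/10}\sum_{e\ {\rm active}}s_e^2 .
\end{equation}
For all but $C(K+K_2)$ points $x$, the point $x$ and all vertices of its tiles are good, and no twin face contains $x$. The tiles at such a point are arranged as in the fcc lattice. Each of them is within $C|s|$ of a regular tile of edge $d$, and they are connected through common faces. Hence $D(x)\le C\sum s_e^2$, where the sum runs over the edges of these tiles, all of which are active. For the remaining points we use $D\le1$. Now \eqref{Hfin} proves the proposition.
\end{proof}

\subsection{Proof of the main results}\label{send}

\begin{proof}[Proof of Theorem \ref{main}]
Item i) is contained in Proposition \ref{pfcc}.

To prove ii), let $X$ be arbitrary. Passing to a sublattice, we may assume that $\Ga$ has no nonzero vector shorter than $100$. Let $X'$ be a maximal separated $\Ga$-periodic subset of $X$, and $K':=\#(X\setminus X')$. Each removed nucleus is within distance $2-\eta$ of $X'$. Hence the corresponding integral in Lemma \ref{lteller} is at least a constant $c>0$, which is independent of $\de$. We apply Proposition \ref{plower} to $X'$, and then Lemmas \ref{lteller} and \ref{ldual}. It follows that the left side of \eqref{mainineq} is at least
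\[
\gamma\sum_{x\in X'}D'(x)+\big(c-W(\de)-pv_d\big)K',
\]
where $D'$ is computed in $X'$. The last bracket exceeds $c/2$ for small $\de$. Since $X'$ is separated, $D'(x)=D(x)$ for all but $CK'$ of its points. This proves \eqref{mainineq} with a smaller $\gamma$.

The inequality in iii) follows from ii), as $p>0$. In the case of equality, $D$ vanishes identically. Then $X$ has minimal distance $d$ and the fcc pattern at every point, so it is congruent to $L_d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cube}]
In view of \eqref{mainineq}, only the upper bound for the infimum needs a proof. Let $l$ be the side of the cube, and put $d'=2-\de':=d(1-6/l)$. For large $N$ we have $\de'<\de_0$. The cube contains $N$ Voronoi cells of $L_{d'}$; let $\Omega$ be their union. We place the nuclei at their centres and take $\rho:=\rho^01_\Omega$, where $\rho^0$ and $\phi^0$ now refer to $L_{d'}$.

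The faces of the Voronoi cells lie in mirror planes of the lattice, so the normal derivative of $\phi^0$ vanishes on them. Hence $\rho$ is admissible. If $\phi$ is its potential, then the field $1_\Omega\na\phi^0-\na\phi$ is divergence free and smooth near the nuclei. It is therefore orthogonal to $\na\phi$, which gives $\E(\rho,X)\le N(E_\at+W(\de'))$. Finally, we apply \eqref{mainineq} with the parameter $\de'$ to the configuration $L_d$:
\[
W(\de')\le W(\de)+p(\de')(v_d-v_{d'})\le W(\de)+CN^{-1/3}.\qedhere
\]
\end{proof}

\appendix
\section{Localization of the Kepler bound}

Here we prove Proposition \ref{pkepler}. It suffices to treat packings, that is, sets with distances at least $2$, with regularity defined by the radius $11$ and the tolerance $\ve/2$. Indeed, the general case follows by a dilation with the factor $2/(2-\eta_0)$, if $\eta_0$ is small compared with $\ve$ and $c_0$.

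\subsection{The Hales--Ferguson inequality}

We recall what we need from \cite[Sections 1--6]{H05} and \cite{FH}; see also \cite{Lag,Rev}. Let $\Lambda$ be a saturated packing, so that no point can be added to it.

The \emph{$Q$-system} of $\Lambda$ is a family of nonoverlapping simplices with vertices in $\Lambda$. It consists of all simplices with edges at most $2.51$, and of some \emph{quarters}. A quarter has five such edges and a diagonal of length between $2.51$ and $\sqrt8$. With any quarter, the $Q$-system contains all quarters with the same diagonal.

The rest of space is divided into sets $\Omega_x$, $x\in\Lambda$. A point is given to the nearest centre that is not screened from it by certain triangles. Each of these triangles is a face of the $Q$-system or has all edges at most $2.51$. The whole construction commutes with translations.

Let $\nu$ be the fraction of the regular octahedron of edge $2$ which is covered by the unit balls at its vertices. For a simplex $S$ with a vertex $x$, set
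\[
\vor(S,x):=4\big(-\nu|S_x|+\tfrac13\sol(S,x)\big).
\]
Here $\sol$ is the solid angle at $x$, and $S_x$ is the part of $S$ nearest to $x$. This function is continued analytically when the circumcentre leaves $S$. The \emph{score} of $x$ is
\[
\sigma(x)=4\big(-\nu|\Omega_x|+\tfrac13\sol(\Omega_x,x)\big)+\sum_{S\ni x}\sigma(S,x),
\]
where $S$ runs over the $Q$-system. We use the following facts.

\medskip\noindent
{\bf (H1)} For each $S$ we have $\sum_{x}\sigma(S,x)=\sum_x\vor(S,x)$. If all edges of $S$ are at most $2.51$, or if $S$ is one of four quarters forming an octahedron, then $\sigma(S,x)$ is a convex combination of the four numbers $\vor(S,\cdot)$.

\medskip\noindent
{\bf (H2)} The score is a continuous function on a compact space of local configurations, the decomposition stars. Its maximum is $8\,{\rm pt}=16\pi/3-4\nu\sqrt{32}$. At a maximum, exactly twelve other centres lie within distance $2.51$ of $x$, and they form the fcc or hcp contact pattern.

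\medskip
The first fact is part of the definition of the score, and the second is the main theorem of \cite{H05}. We convert the score into a volume:
\[
\beta(x):=\frac{16\pi/3-\sigma(x)}{4\nu}=|\Omega_x|+\sum_{S\ni x}\beta(S,x),\qquad
\beta(S,x):=\frac{\sol(S,x)}{3\nu}-\frac{\sigma(S,x)}{4\nu}.
\]
By (H1), $\sum_x\beta(S,x)=|S|$. Hence for periodic $\Lambda$,
\begin{equation}\label{beta}
\sum_{x\in\Lambda}\beta(x)=|T|,\qquad \beta(x)\ge\sqrt{32}.
\end{equation}

\subsection{Regular and irregular points}

For a tile $P$ of $\Lambda$, let $s_P:=\sum_e(|e|-2)$ be the total excess length of its edges. All terms of this sum are nonnegative. The volume of a nearly regular tile increases with each edge length. So at a regular point
\begin{equation}\label{Vgain}
V(x)-\sqrt{32}\ge c\sum_{P\ni x}s_P .
\end{equation}

\begin{lemma}\label{lreg}
At a regular point, $\beta(x)=\sum_{P\ni x}\beta(P,x)$, where for each of these tiles
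\[
\sum_{x'\in P}\beta(P,x')=|P|,\qquad \big|\beta(P,x')-|P|/n_P\big|\le Cs_P .
\]
Here $x'$ runs over the vertices of $P$.
\end{lemma}

\begin{proof}
In a stacking, the only pairs at distance less than $3$ are the edges and the diagonals of the octahedra. So near a regular point, the $Q$-system consists of all tetrahedral tiles and of the four quarters of some octahedral tiles.

For a tetrahedral tile, $\beta(P,x')$ is already defined. When $s_P=0$, the four numbers $\vor(P,\cdot)$ are equal. They depend smoothly on the edges, so (H1) gives the bound.

For an octahedron divided into quarters, let $\beta(P,x')$ be the sum of $\beta(S,x')$ over the quarters containing $x'$. When $s_P=0$, each set $S_{x'}$ is a union of fundamental domains of the octahedral group. The balls cover the fraction $\nu$ of each of them, so $\vor(S,x')=0$. By (H1), in general $\beta(P,x')=\sol(P,x')/(3\nu)+O(s_P)=|P|/6+O(s_P)$.

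An undivided octahedron is convex, and no screening triangle enters its interior. The centre nearest to any of its points is one of its vertices. Hence $\beta(P,x'):=|\Omega_{x'}\cap P|$ is the volume of the part of $P$ nearest to $x'$. This is a Lipschitz function of the shape, and it equals $|P|/6$ when $s_P=0$.
\end{proof}

\begin{lemma}\label{lirr}
There are $r_0\ge20$ and $c'>0$, depending only on $\ve$, such that every irregular point of a saturated packing is within distance $r_0$ of a point with $\beta\ge\sqrt{32}+c'$.
\end{lemma}

\begin{proof}
Otherwise there are saturated packings $\Lambda_n$ with an irregular point at $0$, in which $\beta<\sqrt{32}+1/n$ within distance $n$ of $0$. A subsequence converges locally to a packing. By (H2), every point of the limit has the fcc or hcp pattern. So the limit is a stacking, and $0$ is regular for large $n$ in the subsequence. This is a contradiction.
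\end{proof}

\subsection{Proof of Proposition \ref{pkepler}}

We extend the packing $X$ to a saturated $\Ga$-periodic packing $\Lambda$. Let $\cB$ consist of the added points and the irregular points of $\Lambda$, and put $r(x):=\dist(x,\cB)$. By Lemma \ref{lirr}, there is $c''=c''(\ve)>0$ such that
\begin{equation}\label{gain}
\sqrt{32}\,\#(\Lambda\setminus X)+\sum_{r(x)\le r_0}\big(\beta(x)-\sqrt{32}\big)\ge c''\#\cB .
\end{equation}
We pass gradually from $\beta$ near $\cB$ to $V$ far from $\cB$. For a large constant $A$ and a small $\mu>0$, let
\[
\chi(x):=0\ \mbox{ if }r(x)\le r_0,\qquad \chi(x):=\min\big(1,\ \mu\exp\big((r(x)-r_0)/A\big)\big)\ \mbox{ otherwise}.
\]
If $\cB$ is empty, then $\chi\equiv1$. Set $X_0:=\{x\in\Lambda:\chi(x)=1\}$. These points belong to $X$, and they are regular in $X$ because $r_0\ge20$. By \eqref{beta} and Lemma \ref{lreg},
\begin{equation}\label{split}
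|T|=\sum_{x\in\Lambda}\big[(1-\chi)\beta+\chi V\big](x)+\sum_P\sum_{x\in P}\chi(x)\Big(\beta(P,x)-\frac{|P|}{n_P}\Big),
\end{equation}
where $P$ runs over the tiles having a vertex with $\chi>0$.

The inner sum vanishes if $\chi$ is constant on the vertices of $P$. Otherwise, let $x_P$ be a vertex at which $\chi$ is smallest, so that $x_P\notin X_0$. The diameter of $P$ is less than $3$, and there are two cases.

If $\chi(x_P)>0$, then the inner sum is at least $-CA^{-1}\chi(x_P)s_P$. We fix $A$ so large that, by \eqref{Vgain}, all these errors are absorbed by the terms $\chi(x)(V(x)-\sqrt{32})$ with $x\notin X_0$.

If $\chi(x_P)=0$, then the inner sum is at least $-C\mu$. There are at most $Cr_0^3\#\cB$ such tiles.

Now \eqref{beta}, \eqref{gain} and \eqref{split} give
\[
|T|\ge\sum_{x\in X_0}V(x)+\sqrt{32}\,\#(X\setminus X_0)+\big(c''-C\mu r_0^3\big)\#\cB .
\]
We fix $\mu$ so that the last bracket is positive. Every point of $X\setminus X_0$ is within distance $r_0+A\log(1/\mu)$ of $\cB$. Hence $\#(X\setminus X_0)\le C(\ve)\#\cB$, and \eqref{kepler} follows. \qed

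\end{document}
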